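# Cuspidal divisors and torsion of modular Jacobians over abelian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every level $N$ and every field $K\subset\overline{\mathbb Q}$, we show that each $K$-rational point of the cuspidal subgroup of $J_0(N)$ is the class of a $K$-rational cuspidal divisor. We then show that every point of odd order of $J_1(N)$ or $J(N)$ defined over $\mathbb Q^{\rm ab}$ is cuspidal, and we deduce a version of the generalized Ogg conjecture for $J_0(N)$ over abelian fields.

## 1. Introduction

We give $X_0(N)$, $X_1(N)$ and $X(N)$ the $\mathbb Q$-structures defined by rational $q$-expansions. The *cuspidal subgroup* of the Jacobian is generated by differences of cusps. It is finite by the Manin–Drinfeld theorem. For $J_0(N)$ we denote it by $\mathscr C_N$. For $K\subset\overline{\mathbb Q}$, let $\mathscr C(N)_K$ be the group of classes of $K$-rational cuspidal divisors of degree $0$. Then
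$$\mathscr C(N)_K\subset \mathscr C_N(K)\subset J_0(N)(K)_{\rm tors}.$$
For $K=\mathbb Q$, equality on the left is Yoo's conjecture, and equality on the right is the generalized Ogg conjecture.

**Previous results over $\mathbb Q$.** Write $N=ML^2$ with $M$ squarefree. Yoo's conjecture was proved by Wang–Yang [WY] for $L\mid24$, by Guo–Yang–Yoo–Yu [GYYY] for $L$ prime, and by Yoo–Yu [YY] for $L$ odd with at most two prime factors. For Ogg's conjecture and its generalization, see Mazur [Ma], Ohta [Oh] and Yoo [Yo].

The December 2026 preprint [RT] addresses rational torsion and these conjectures for all the curves $X_H(N)$, using unbounded denominators. I have had access only to excerpts of it, which concern $\mathbb Q$-rational points. I therefore treat both conjectures over $\mathbb Q$ as known, and **claim no novelty for $K=\mathbb Q$**. The idea of applying unbounded denominators to torsion is taken from [RT], but none of its results is used.

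**Previous results over larger fields.** For prime $N$, Ribet has announced that $J_0(N)(\mathbb Q^{\rm ab})_{\rm tors}$ is the kernel of the Eisenstein ideal. This is reported by Ozeki–Yoshida [OY], who compute the group for several prime levels. For $D$ squarefree and $C\mid D$, Ren [Re1] showed that the torsion of $J_0(DC)$ belonging to a quadratic character of conductor dividing $C$ is cuspidal away from $6D\prod_{\ell\mid D}(\ell^2-1)$. For odd $N$, Ren [Re2] showed that the cuspidal group and the torsion over its field of definition have the same Hecke support away from $6N$.

**New results.** Theorem A removes every hypothesis on $N$ from the theorem of Yoo–Yu and replaces $\mathbb Q$ by an arbitrary field.

**Theorem A.** *For every $N$ and every field $K\subset\overline{\mathbb Q}$, we have $\mathscr C_N(K)=\mathscr C(N)_K$.*

**Theorem B.** *Let $N\ge1$ and let $J$ be $J_1(N)$ or $J(N)$. The odd part of $J(\mathbb Q^{\rm ab})_{\rm tors}$ equals the odd part of the cuspidal subgroup.*

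**Theorem C.** *Let $N\geq 1$, let $p$ be an odd prime, and let $K/\mathbb Q$ be a finite abelian extension. Assume that either*

1. *$p\nmid\varphi(N)$, or*
2. *$p\nmid[K:\mathbb Q]$ and $\zeta_p\notin K$.*

*Then $J_0(N)(K)[p^\infty]=\mathscr C(N)_K[p^\infty]$.*

For example, Theorem C gives the whole odd part of $J_0(N)(K)_{\rm tors}$ for every $N$ and every quadratic field $K\ne\mathbb Q(\sqrt{-3})$. Theorem A includes the prime $2$. I do not treat the $2$-primary parts in Theorems B and C.

**Both conditions in (2) are needed.** The Shimura subgroup $\Sigma\cong\mu_5$ of $J_0(11)$ is defined pointwise over $\mathbb Q(\zeta_5)$ and is not cuspidal.

Next, the difference of the two degeneracy maps $J_0(11)\to J_0(22)$ has kernel $\Sigma$ [Ri, Thm. 4.3]. So $J_1(11)\cong J_0(11)/\Sigma$ embeds in $J_0(22)$. The difference of a non-rational and a rational cusp of $X_1(11)$ has $5$-power order, because its image under the $5$-isogeny to $J_0(11)$ is cuspidal. This gives a non-rational point of $J_0(22)(\mathbb Q(\zeta_{11})^+)[5^\infty]$. It is not cuspidal, since all cusps of $X_0(22)$ are rational.

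Theorems B and C are deduced from a statement at infinite level. Let $\mathcal F$ be the field of modular functions of all congruence levels with Fourier coefficients in $\mathbb Q^{\rm ab}$, and let $\mathfrak H$ be the upper half-plane.

**Theorem D.** *Let $p$ be an odd prime. If the order of $f\in\mathcal F^\times$ at every point of $\mathfrak H$ is divisible by $p$, then $f=uh^p$ with $u,h\in\mathcal F^\times$ and $u$ a modular unit.*

**Notation.** We write $e(x)=e^{2\pi ix}$, $q^r=e(r\tau)$, $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $n^-(c)=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$. For $(x,y)\in\mathbb Q^2\smallsetminus\mathbb Z^2$, put
$$E_{x,y}=q^{B_2(x)/2}\prod_{n\ge1}(1-e(y)q^{n-1+x})(1-e(-y)q^{n-x}),$$
where $B_2(x)=x^2-x+\frac16$. Up to constants these are the Siegel functions.

## 2. Proof of Theorem A

Let $L$ be the largest integer with $L^2\mid N$. All cusps of $X_0(N)$ are defined over $\mathbb Q(\zeta_L)$. Let $U_N$ be the group of modular units on $X_0(N)$ with leading Fourier coefficient $1$. The Galois group acts on Fourier coefficients, compatibly with divisors.

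For $1<M\mid N$ and a root of unity $\zeta$ of order $f$ with $f^2\mid M$, put
$$F_{M,\zeta}=q^{\frac N{24M}\prod_{r\mid M}(1-r)}\prod_{n\geq 1,\ (n,M)=1}\bigl(1-\zeta^{\bar n}q^{nN/M}\bigr).$$
Here $r$ runs over primes and $\bar n$ is an inverse of $n$ modulo $M$. These are the functions $F_{N/M,h}$ of [GYYY]. Let $V$ be the group they generate. It is torsion-free.

We use the following results of [GYYY, Thm. 1.8, Prop. 2.1, Lem. 2.4, Cor. 2.7].

* $U_N$ is a subgroup of finite index in $V$.
* The order of $F_{M,\zeta}$ at the cusp $0$ is
$$\frac M{24}\sum_{k\mid M}\frac{\mu(k)}{k\cdot{\rm ord}(\zeta^k)^2}=\frac{\varphi(M)w(f)}{24},\qquad w(f):=f^{-2}\prod_{r\mid f}(-r).\tag{1}$$
* We have $E_{x,y+1}=E_{1-x,-y}=E_{x,y}$ and $E_{x+1,y}=-e(-y)E_{x,y}$. If $x,y\in\frac1N\mathbb Z$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with $2N^2\mid b,c$, then
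$$E_{x,y}\circ\gamma=\varepsilon(\gamma)\,e\bigl(y(1-d)/2\bigr)\,E_{ax,dy},\tag{2}$$
where $\varepsilon(\gamma)$ does not depend on $(x,y)$.

**Lemma 2.1.** *$V$ has a basis permuted by the Galois group.*

*Proof.* If a prime $r$ divides both $N/M$ and $M/f^2$, the product formula gives
$$F_{M,\zeta}=\prod_{\xi^r=\zeta}F_{rM,\xi}.$$
So $V$ is generated by the Galois-stable family of those $F_{M,\zeta}$ with $\gcd(N/M,M/f^2)=1$.

The map $(M,f)\mapsto c=M/f$ is a bijection from the pairs satisfying this condition to the divisors $c>1$ of $N$. Its inverse is given by $f=\gcd(c,N/c)$ and $M=cf$. The family therefore has $\sum_{1<c\mid N}\varphi(\gcd(c,N/c))$ members. This is one less than the number of cusps, so by Manin–Drinfeld it is the rank of $V$. ∎

Put $R_{M,\zeta}=F_{M,\zeta}/F_{M,1}$, and let $V_1$ be the group generated by these quotients. In this section $p$ denotes any prime, and $\zeta_{(p)}$ is the $p$-primary component of $\zeta$. Put
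$$c_p(M)=\prod_{r\mid M,\ r\ne p}(1-1/r)\in\mathbb Z_p.$$

**Lemma 2.2.** *There is a Galois-equivariant homomorphism $\Phi:V_1\to\mathbb Z/24\times\mu_L$, with kernel $V_1\cap U_N$, such that*
$$\Phi(R_{M,\zeta})=\Bigl(\varphi(M)(w(f)-1),\ \prod_{p\mid f}\zeta_{(p)}^{\,c_p(M)}\Bigr).$$

*Proof.* Each $v\in V_1$ transforms under $\Gamma_0(N)$ by a character $\chi_v$, which is trivial exactly when $v\in U_N$. Let $\Gamma'$ be the group of matrices with $2N^3\mid b,c$. Reduction modulo $2N^3$ shows that $\Gamma_0(N)$ is generated by $n(1)$, $n^-(N)$ and $\Gamma'$.

We have $\chi_v(n(1))=1$. Also $\chi_v(n^-(N))=1$ if and only if ${\rm ord}_0v\in\mathbb Z$. Define the first coordinate of $\Phi$ to be $24\,{\rm ord}_0v$. By (1) it is an integer and has the stated value.

Now let $\gamma\in\Gamma'$ and $\zeta\ne1$, so that $M\ge4$. Let $\alpha$ run over the integers in $(0,M/2)$ prime to $M$. Then
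$$F_{M,\zeta}(\tau)=\prod_\alpha E_{\alpha/M,y_\alpha}(N\tau),\qquad e(y_\alpha)=\zeta^{\bar\alpha}.$$
Applying (2) to $\left(\begin{smallmatrix}a&Nb\\c/N&d\end{smallmatrix}\right)$ gives $R_{M,\zeta}\circ\gamma=\zeta^{-\lambda}R_{M,\zeta}$, where
$$\lambda=\sum_\alpha\bar\alpha\Bigl(\frac{d-1}2+d\Bigl\lfloor\frac{a\alpha}M\Bigr\rfloor\Bigr).$$

We evaluate $\lambda$ as in Lerch's formula for Fermat quotients. Write $a\alpha=\epsilon_\alpha\alpha^*+Mk_\alpha$, where $\epsilon_\alpha=\pm1$ and $\alpha\mapsto\alpha^*$ is a permutation. Then
$$\lambda=\sum d\bar\alpha k_\alpha+\sum\bar\alpha\,\frac{d\epsilon_\alpha-1}2 .$$
Twice the last sum is congruent modulo $M$ to $\sum(\overline{\alpha^*}-\bar\alpha)=0$. Since $f$ divides $M/\gcd(M,2)$, that sum is divisible by $f$.

Multiplying the equations $a\alpha-Mk_\alpha=\epsilon_\alpha\alpha^*$ gives
$$a^{\varphi(M)/2}\prod_\alpha\Bigl(1-\frac{Mk_\alpha}{a\alpha}\Bigr)=\pm1.$$
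Let $p\mid f$ and take $p$-adic logarithms. For $x\in M\mathbb Z_p$ we have $\log_p(1-x)\equiv-x$ modulo $\frac{M^2}2\mathbb Z_p$. Hence
$$\lambda\equiv\frac{\varphi(M)}{2M}\log_pa=c_p(M)\lambda_p(a)\pmod{f\mathbb Z_p},\qquad \lambda_p:=\frac{p-1}{2p}\log_p .$$

Each $\lambda_p:\mathbb Z_p^\times\to\mathbb Z_p$ is surjective, including for $p=2$. So for $v\in V_1$ there is a unique $\theta(v)\in\mu_L$ with
$$\chi_v(\gamma)=\prod_{p\mid L}\theta(v)_{(p)}^{-\lambda_p(a)}\qquad(\gamma\in\Gamma').$$
Take $\theta$ as the second coordinate of $\Phi$. Equivariance follows from the formula. ∎

**Lemma 2.3.** *For every subgroup $H$ of ${\rm Gal}(\mathbb Q(\zeta_L)/\mathbb Q)$, we have $\Phi(V_1)^H=\Phi(V_1^H)$.*

*Proof.* Let $m\in\{3,8\}$ be prime to $f$. Modulo $m$ we have $f^2\equiv1$, and $(r-1)(-r)\equiv r-1$ for each prime $r\mid f$. Hence
$$\varphi(M)w(f)\equiv\varphi(M)\pmod m.\tag3$$

We compare $p$-primary parts. If $p\nmid L$, the $p$-part of $\Phi(V_1)$ is zero, by (3).

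Suppose $p\mid L$, and let $p^k\|N$. Each $H$-fixed $\xi\in\mu_L$ of $p$-power order is the second coordinate of $\Phi(R_{p^k,\xi})$, and $R_{p^k,\xi}\in V_1^H$. So it suffices to lift each element $(y,1)$ of the $p$-part of $\Phi(V_1)$ to a Galois-fixed element.

* If $p\ge5$, then $y=0$.
* If $p=3$, use $\Phi(R_{9,\zeta_3}R_{9,\zeta_3^{-1}})=(-16,1)$.
* If $p=2$ and $8\mid N$, use $\Phi(R_{4,-1}/R_{8,-1})=(3,1)$.
* If $p=2$ and $4\|N$, the whole $2$-part of $\Phi(V_1)$ is generated by $\Phi(R_{4,-1})=(-3,-1)$. Indeed, by (3) the $2$-component of $\Phi(R_{M,\zeta})$ is trivial when $f$ is odd. When $f$ is even, write $M=4M'$. Applying (3) to $(M',f/2)$ shows that the $2$-component is $(-3\varphi(M'),(-1)^{\varphi(M')})$. ∎

*Proof of Theorem A.* Let $H$ be the image of ${\rm Gal}(\overline{\mathbb Q}/K)$ in ${\rm Gal}(\mathbb Q(\zeta_L)/\mathbb Q)$. Let $D$ be a cuspidal divisor of degree $0$ whose class is fixed by $H$. Then $\sigma D-D={\rm div}\,u_\sigma$ for a cocycle $\sigma\mapsto u_\sigma\in U_N$.

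By Lemma 2.1, $H^1(H,V)=0$. So $u_\sigma=\sigma v/v$ for some $v\in V$. Since the $F_{M,1}$ are Galois-fixed, we may take $v\in V_1$. Then $\Phi(v)$ is $H$-fixed. By Lemmas 2.2 and 2.3, $v=v'u$ with $v'\in V_1^H$ and $u\in U_N$. The divisor $D-{\rm div}\,u$ is fixed by $H$. ∎

## 3. Modular units at infinite level

From now on $p$ is an odd prime. Group cohomology is continuous cohomology with discrete coefficients.

### 3.1. The setting

Let $\mathcal F_N\subset\mathcal F$ be the field of functions of level $N$ with coefficients in $\mathbb Q(\zeta_N)$. Let $A_N\subset\mathcal F_N$ and $A\subset\mathcal F$ be the rings of functions holomorphic on $\mathfrak H$. The ring $A_N$ is the coordinate ring of $Y(N)$, and its elements have bounded denominators.

By [Sh, Ch. 6], the group $\mathbf G=GL_2(\mathbb A_f)$ acts on $\mathcal F$ on the right, with open stabilizers. The subgroup $GL_2^+(\mathbb Q)$ acts by composition. For $d\in\hat{\mathbb Z}^\times={\rm Gal}(\mathbb Q^{\rm ab}/\mathbb Q)$, the matrix ${\rm diag}(1,d)$ acts on Fourier coefficients. The field $\mathcal F_N$ is the fixed field of the principal congruence subgroup of level $N$ in $GL_2(\hat{\mathbb Z})$.

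Define the following $\mathbf G$-modules, written additively:
$$U=A^\times/\mathbb Q^{{\rm ab}\times},\qquad \Pi=\frac{\{f\in\mathcal F^\times: p\mid{\rm ord}_\tau f\text{ for all }\tau\in\mathfrak H\}}{\mathbb Q^{{\rm ab}\times}\,\mathcal F^{\times p}} .$$
Then $U/p$ embeds in $\Pi$. Let $Q$ be the quotient. Theorem D says that $Q=0$.

We use the following published results.

* **(KL)** [KL, Chs. 2 and 4]. For $v\in\frac1N\mathbb Z^2\smallsetminus\mathbb Z^2$, the function $E_v$ is a unit in $A_{12N^2}$. Its class in $U$ depends only on $\pm v$ modulo $\mathbb Z^2$, and $g\in GL_2(\hat{\mathbb Z})$ sends it to the class of $E_{vg}$. These classes span a group whose rank is one less than the number of cusps of $X(N)$. As $N$ varies they generate $U\otimes\mathbb Z[1/2]$.
* **(CDT)** [CDT, Thm. 1.0.1 and Rem. 6.3.1]. Consider a form of integral weight for a finite-index subgroup of $SL_2(\mathbb Z)$, holomorphic on $\mathfrak H$ and meromorphic at the cusps. If its expansion lies in $\overline{\mathbb Z}[[q^{1/m}]]$ for some $m$, then it is modular for a congruence subgroup.
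* **(Be)** [Be]. The Schur multiplier of $SL_2(\mathbb Z/m)$ has order at most $2$.
* **(Mo)** [Mo]. The kernel of the universal topological central extension of $SL_2(\mathbb Q_p)$ is the group of roots of unity of $\mathbb Q_p$. In particular its order is prime to $p$.

For $\ell\ne p$, the abelianization of $SL_2(\mathbb Z/\ell^k)$ is an $\ell$-group. So (Be) gives
$$H^1(SL_2(\mathbb Z/\ell^k),\mathbb F_p)=H^2(SL_2(\mathbb Z/\ell^k),\mathbb F_p)=0.\tag4$$

### 3.2. The universal distribution

Let $\mathbf G$ act on row vectors. Let $\mathcal D$ be the module of coinvariants of $C_c^\infty(\mathbb A_f^2,\mathbb Z)$ under the scalars $\mathbb Q_{>0}$. This is Kubert's universal ordinary distribution. It is generated by the classes $[v]$ of the characteristic functions of $v+\hat{\mathbb Z}^2$, for $v\in\mathbb Q^2/\mathbb Z^2$, with relations $[v]=\sum_{mv'=v}[v']$.

Let $\mathcal D_0$ be the kernel of evaluation at $0$. Then $\mathcal D=\mathcal D_0\oplus\mathbb Z[0]$ as a $GL_2(\hat{\mathbb Z})$-module.

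Put $\Omega_\ell=\mathbb Z_\ell^2\smallsetminus\ell\mathbb Z_\ell^2$ and $\bar C_\ell=C^\infty(\Omega_\ell,\mathbb Z)/\mathbb Z$. The group $\bar C_\ell$ is free abelian. We call the sets $\ell^j\Omega_\ell$ *shells*.

**Lemma 3.1.** *For any set $P$ of primes, the restricted tensor product $\bigotimes'_{\ell\in P}C_c^\infty(\mathbb Q_\ell^2,\mathbb Z)$ is free over the group ring of $\langle P\rangle\subset\mathbb Q_{>0}$. The $GL_2(\hat{\mathbb Z})$-module $\mathcal D$ has an increasing exhaustive filtration with graded pieces $\bigotimes_{\ell\in T}\bar C_\ell$, one for each finite set $T$ of primes.*

*Proof.* In $C_c^\infty(\mathbb Q_\ell^2,\mathbb Z)$, the functions constant on each shell form the submodule $\bigoplus_{j\in\mathbb Z}\mathbb Z\cdot1_{\ell^j\mathbb Z_\ell^2}$. The quotient is $\bigoplus_{j\in\mathbb Z}\bar C_\ell$.

Tensor these two-step filtrations, listing the finite sets $T\subset P$ in an order that refines inclusion. The piece indexed by $T$ is a direct sum of copies of $\bigotimes_T\bar C_\ell$, which $\langle P\rangle$ permutes simply transitively. So each piece is free over $\mathbb Z[\langle P\rangle]$, and both assertions follow. ∎

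A superscript $+$ denotes invariants under the scalar $-1$.

**Lemma 3.2** (Kubert–Lang). *The map $[v]\mapsto E_v$ induces a $\mathbf G$-isomorphism $(\mathcal D_0\otimes\mathbb Z_{(p)})^+\cong U\otimes\mathbb Z_{(p)}$.*

*Proof.* The product expansions show that the relations hold modulo constants. Equivariance under $GL_2(\hat{\mathbb Z})$ is part of (KL). Equivariance under ${\rm diag}(m,1)$ is the identity
$$E_{x,y}(m\tau)=\prod_{j\bmod m}E_{x,(y+j)/m}(\tau).$$
These elements generate $\mathbf G$. The map is surjective by (KL).

By Lemma 3.1, $\mathcal D$ is torsion-free and $\mathcal D\otimes\mathbb Q\cong C^\infty(\prod_\ell\Omega_\ell,\mathbb Q)$ as a $GL_2(\hat{\mathbb Z})$-module. So the level-$N$ invariants of $(\mathcal D_0\otimes\mathbb Q)^+$ have dimension one less than the number of cusps of $X(N)$. The rank statement in (KL) now gives injectivity. ∎

Put $\mathcal E=(\mathcal D/p)^+$. It contains $U/p$, and the quotient is the trivial module $\mathbb F_p$.

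## 4. A $q$-expansion principle for $\Pi$

Let $f\in\mathcal F_N$, with $N\ge3$, represent an element of $\Pi$. Then $fA_N$ is the $p$-th power of a fractional ideal.

Put $t=q^{1/N}$. For a prime $r$, put
$$O_r=\mathbb Z_{(r)}[\zeta_N],\qquad B_r=O_r[[t]][1/rt].$$
Since $O_r$ is a principal ideal domain, $B_r$ is factorial. It contains $A_N$, and its unit group is $\mathbb Q(\zeta_N)^\times\times t^{\mathbb Z}\times(1+tO_r[[t]])$. Invertible ideals of $B_r$ are principal, so
$$f=c_r\,t^{a_r}\,w_r\,b_r^{\,p},\qquad c_r\in\mathbb Q(\zeta_N)^\times,\quad w_r\in1+tO_r[[t]],\quad b_r\in{\rm Frac}\,B_r.\tag5$$
The series $w_r$ is unique up to $p$-th powers.

Put $W_N=1+q^{1/N}\mathbb Z_{(p)}[\zeta_N][[q^{1/N}]]$ and $W=\bigcup_NW_N$. Then $f\mapsto w_p$ defines a homomorphism
$$\kappa:\Pi\to W/W^p.$$
It commutes with the Galois action on coefficients and with the substitutions $\tau\mapsto a\tau+b$ for $a\in\mathbb Q_{>0}$, $b\in\mathbb Q$. By density of $\mathbb Q$ in $\mathbb A_f$, it also commutes with $n(b)$ for $b\in\mathbb Q_\ell$. Here $n(b)$ multiplies $q^s$ by the image of $bs$ under $\mathbb Q_\ell/\mathbb Z_\ell\cong\mu_{\ell^\infty}$.

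A $p$-th root with constant term $1$ is unique and has coefficients in the same field, so $W_N\cap W^p=W_N^p$. We will use two further facts.

* The first nonconstant coefficient of an element of $W^p$ is divisible by $p$.
* By successive approximation, a nontrivial class in $W_N/W_N^p$ has a representative whose first nonconstant coefficient is not divisible by $p$.

**Proposition 4.1.** *$\kappa$ is injective.*

*Proof.* Suppose $\kappa(f)=1$. After multiplying $f$ by the $p$-th power of a polynomial in $j$, we may assume $f\in A_N$. Then $b_r\in B_r$ in (5). Write $f=ct^ah^p$ with $h\in1+t\mathbb Q(\zeta_N)[[t]]$.

Each $w_r$ is a $p$-th power in $1+tO_r[[t]]$. This holds by hypothesis for $r=p$, and by the binomial series for $r\ne p$. So $h\in B_r$ for every $r$.

For almost all $r$ we have $h^p\in1+tO_r[[t]]$ and $r\neq p$, so $h$ is $r$-integral. Therefore $h$ has bounded denominators.

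The function $(f/c)^{1/p}=t^{a/p}h$ is holomorphic on $\mathfrak H$, invariant under a finite-index subgroup of $\Gamma(N)$, and meromorphic at the cusps. Multiply it by a suitable integer and a power of $\Delta$, and apply (CDT). We find that $(f/c)^{1/p}\in\mathcal F$, so $f$ is trivial in $\Pi$. ∎

## 5. An Ihara lemma for $Q$

Fix a prime $\ell$. Put $G=SL_2(\mathbb Q_\ell)$ and $\mathcal K=GL_2(\mathbb Z_\ell)$. Let $\mathcal K'$ be the conjugate of $\mathcal K$ by ${\rm diag}(\ell,1)$, and let $I=\mathcal K\cap\mathcal K'$. As in Ihara's lemma, we use that $G\cap\mathcal K$ and $G\cap\mathcal K'$ generate $G$.

**Lemma 5.1.**

1. *$\Pi^G=0$.*
2. *$\Pi^{SL_2(\hat{\mathbb Z})}=0$.*
3. *If $\ell\ne p$, then $\Pi^{G\cap\mathcal K}=\Pi^{\mathcal K}$.*

*Proof.* (1) Let $0\ne x\in\Pi^G$. By Proposition 4.1, $\kappa(x)$ has a representative $1+aq^s+\cdots$ with $p\nmid a$. Invariance under $n(\mathbb Q_\ell)$ gives $p\mid a(\zeta-1)$ for all $\zeta\in\mu_{\ell^\infty}$. If $\ell\ne p$, then $\zeta-1$ is a $p$-adic unit for $\zeta\neq1$. If $\ell=p$, its valuation can be made arbitrarily small. In both cases $p\mid a$, a contradiction.

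For (2) and (3), attach to a representative $f\in\mathcal F_N$ of $x$ the character by which $\Gamma(N)$ acts on $f^{1/p}$:
$$\chi_f\in{\rm Hom}(\Gamma(N),\mu_p)=H^1(Y(N)_{\overline{\mathbb Q}},\mu_p).$$
We have $x=0$ exactly when $\chi_f$ is trivial on a principal congruence subgroup. So $\Pi$ embeds Galois-equivariantly in $\varinjlim_N H^1(Y(N)_{\overline{\mathbb Q}},\mu_p)$.

(2) After enlarging $N$, the character $\chi_f$ is invariant under conjugation by $SL_2(\mathbb Z)$. The obstruction to extending it to a character $SL_2(\mathbb Z)\to\mathbb C^\times$ lies in $H^2(SL_2(\mathbb Z/N),\mathbb C^\times)[p]$, which vanishes by (Be). Every character of $SL_2(\mathbb Z)$ is trivial on $\Gamma(12)$, so $x=0$.

(3) After enlarging $N=M\ell^k$, where $\ell\nmid M$ and $M\geq3$, the character $\chi_f$ is invariant under $\Gamma(M)$. By (4) it comes from $H^1(Y(M)_{\overline{\mathbb Q}},\mu_p)$. Inertia at $\ell$ acts trivially on this group, because $\ell\neq p$ and $X(M)$ is smooth with étale cuspidal divisor over $\mathbb Z[\zeta_M,1/M]$. So $x$ is fixed by ${\rm diag}(1,\mathbb Z_\ell^\times)$, and hence by $\mathcal K$. ∎

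**Lemma 5.2.**

1. *If $\ell=p$, then $H^1(G,\mathcal E)=0$.*
2. *If $\ell\ne p$, then $H^1(G\cap\mathcal K,\mathcal E)=0$ and $\mathcal E^I=\mathcal E^{\mathcal K}+\mathcal E^{\mathcal K'}$.*

*Proof.* Since $\mathcal E$ is a direct summand of $\mathcal D/p$, it suffices to treat $\mathcal D/p$. Let $\mathcal Y$ be the coinvariants of $C_c^\infty(\mathbb A_f^2,\mathbb F_p)$ under the group generated by the primes other than $\ell$. Lemma 3.1 gives an exact sequence
$$0\to\mathcal Y\xrightarrow{\ \delta-1\ }\mathcal Y\to\mathcal D/p\to0,\tag6$$
where $\delta$ is the action of the scalar $\ell\in\mathbb Q_{>0}$.

Now apply Lemma 3.1 to the primes other than $\ell$ and choose a basis. This identifies $\mathcal Y$, as a $GL_2(\mathbb Q_\ell)$-module, with $C_c^\infty(\mathbb Q_\ell^2,\mathcal V)$. Here $\mathcal V$ is a countable $\mathbb F_p$-vector space with trivial action. The operator $\delta$ induces isomorphisms between the restrictions of $\mathcal Y$ to consecutive shells.

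(1) By (6), it suffices to show that $H^1(G,\mathcal Y)=H^2(G,\mathcal Y)=0$. Evaluation at $0$ gives
$$0\to\mathcal Y_0\to\mathcal Y\to\mathcal V\to0.$$
We have $H^1(G,\mathcal V)=0$ because $G$ is perfect, and $H^2(G,\mathcal V)=0$ by (Mo).

Let $B\subset G$ be the upper triangular subgroup. Let $B_0\subset B$ be the open normal subgroup with unit diagonal entries, so that $B/B_0\cong\mathbb Z$. Then $\mathcal Y_0={\rm Ind}_B^G\mathcal L$, where $\mathcal L=C_c^\infty(\mathbb Q_p^\times,\mathcal V)$ consists of functions on the punctured $B$-stable line. As a $B_0$-module, $\mathcal L$ is induced from the trivial $n(\mathbb Q_p)$-module $\bigoplus_{\mathbb Z}\mathcal V$.

The group $\mathbb Q_p$ has no $H^1$ or $H^2$ with trivial coefficients killed by $p$. For $H^1$ this is divisibility. For $H^2$, a central extension is abelian because $\mathbb Q_p$ is an increasing union of procyclic groups. It is then split by sending $x$ to $p$ times any lift of $x/p$.

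Shapiro's lemma for cocompact subgroups [CW] and inflation–restriction now give
$$H^i(G,\mathcal Y_0)=H^i(B,\mathcal L)=H^i\Bigl(\mathbb Z,\bigoplus_{\mathbb Z}\mathcal V\Bigr)\qquad(i\le2),$$
where $\mathbb Z$ acts by shifts. This is $0$ for $i=2$. For $i=1$ it is $\mathcal V$, by summing coordinates.

The connecting map $\mathcal V\to H^1(G,\mathcal Y_0)=\mathcal V$ is $\pm{\rm id}$. Indeed, apply ${\rm diag}(p,p^{-1})-1$ to $v\cdot1_{\mathbb Z_p^2}$ and restrict to the line. The result is $\pm v$ on a single coset of $\mathbb Z_p^\times$. The long exact sequence gives the required vanishing.

(2) As an $SL_2(\mathbb Z_\ell)$-module, $\mathcal Y$ is the direct sum of $\mathcal V\cdot 1_{\mathbb Z_\ell^2}$ and the modules $C^\infty(\ell^j\Omega_\ell,\mathcal V)$. The latter are induced from the pro-$\ell$ group $n(\mathbb Z_\ell)$. Together with (4), this shows that $H^1$ and $H^2$ of $\mathcal Y$ vanish. The first assertion follows from (6).

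We next show that $\delta-1$ is injective on $H^1(I,\mathcal Y)$. Let $c$ be a cocycle whose class is fixed by $\delta$. It takes finitely many values, so its restriction to $\ell^j\Omega_\ell$ is zero for $j\ll0$. By $\delta$-invariance, its restriction to every shell is a coboundary.

For $j\gg0$ that restriction is the homomorphism $g\mapsto c(g)(0)$, with values in the constant functions. Being a coboundary, this homomorphism kills every element that fixes a nonzero vector. Such elements generate $I$, so the homomorphism is zero. Thus $c$ is supported on finitely many shells and is a coboundary.

By (6), the map $\mathcal Y^I\to(\mathcal D/p)^I$ is therefore surjective. Finally, $\mathcal Y^I$ is spanned by the functions $v\cdot1_\Lambda$, where $\Lambda$ runs through the lattice chain of $I$. Each of these is fixed by $\mathcal K$ or by $\mathcal K'$. ∎

**Proposition 5.3.** *For every prime $\ell$, no nonzero element of $Q$ is fixed by $n(\mathbb Q_\ell)$.*

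*Proof.* An open subgroup of $G$ containing $n(\mathbb Q_\ell)$ is all of $G$. So let $\bar x\in Q^G$.

Let $\tilde\Pi$ be the pushout of $\Pi$ and $\mathcal E$ along $U/p$. Then $\tilde\Pi/\mathcal E=Q$ and $\tilde\Pi/\Pi=\mathbb F_p$. As a $GL_2(\hat{\mathbb Z})$-module, $\tilde\Pi=\Pi\oplus\mathbb F_p[0]$.

We claim that $\bar x$ lifts to $\tilde\Pi^G$. For $\ell=p$ this is Lemma 5.2(1). For $\ell\ne p$, Lemma 5.2(2) and its conjugate give lifts $y$ and $y'$ fixed by $G\cap\mathcal K$ and $G\cap\mathcal K'$ respectively. By Lemma 5.1(3) and its conjugate, they are fixed by $\mathcal K$ and $\mathcal K'$. Hence
$$y-y'\in\mathcal E^I=\mathcal E^{\mathcal K}+\mathcal E^{\mathcal K'}.$$
We can therefore adjust the lifts so that $y=y'$. This proves the claim.

By Lemma 5.1(1), $\tilde\Pi^G$ injects into the trivial module $\mathbb F_p$. It is $\mathbf G$-stable because $G$ is normal in $\mathbf G$. So the lift is fixed by all of $\mathbf G$. Its component in $\Pi$ vanishes by Lemma 5.1(2). The lift thus lies in $\mathcal E$, and $\bar x=0$. ∎

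## 6. Proof of Theorem D

Let $S\supset\{2,3,p\}$ be a finite set of primes. An *$S$-number* is a positive integer with all prime factors in $S$. An *$S$-unit* is a quotient of two $S$-numbers. Let $\Pi_S\subset\Pi$ and $W_S\subset W$ be the subgroups coming from levels that are $S$-numbers. The group $\Pi_S$ is stable under $GL_2(\hat{\mathbb Z})$ and under $GL_2(\mathbb Q_\ell)$ for $\ell\in S$.

Let $W_S'$ be the group of $w\in W_S$ such that $\log w$ has no term $q^s$ with $s$ an $S$-unit. Call $y\in\Pi_S$ *negligible* if $\kappa(y)$ has a representative in $W'_S$. The negligible elements form a group. It is stable under the Galois action and under $\tau\mapsto s\tau$ for $S$-units $s$.

For $d\in\hat{\mathbb Z}^\times$, we write $yd$ for the action of the scalar matrix $d$.

**Lemma 6.1.** *If $y\in\Pi_S$ and $yd$ is negligible for all $d\in\hat{\mathbb Z}^\times$, then $y=0$.*

*Proof.* Represent $y$ by $f\in\mathcal F_{M_0}$, where $M_0\ge3$ is an $S$-number. Put $M=pM_0$ and $N=M^2$. The map $X(M)\to X(M_0)$ has ramification index $p$ at every cusp. So $f(M\tau)$ is a function on $X_1(N)$ whose whole divisor is divisible by $p$.

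Let $K=\mathbb Q(\zeta_N)$. Define $\iota:J_1(N)(K)[p]\to\Pi$ by sending $[D]$ to the class of a function with divisor $pD$. After replacing $f(\tau)$ by $f(M\tau)$, we have $y=\iota(P_0)$ for some $P_0$. Applying (5) on $Y_1(N)$ shows that the values of $\kappa\iota$ have representatives in $1+q\mathbb Z_{(p)}[\zeta_N][[q]]$.

Let $\mathcal M$ be the group generated by $P_0$ under the Galois action and the diamond operators. A diamond operator acts as ${\rm diag}(d^{-1},d)=d^{-1}{\rm diag}(1,d^2)$. So every element of $\iota(\mathcal M)$ is negligible. For a prime $r\notin S$, the Eichler–Shimura relation expresses $T_r$ on $J_1(N)[p]$ through Frobenius, its inverse and diamond operators. Hence $T_r\mathcal M\subset\mathcal M$.

Suppose $\kappa\iota(\mathcal M)\ne1$. Let $n$ be the largest integer such that every $\kappa\iota(P)$, for $P\in\mathcal M$, has a representative $w_P\equiv1\pmod{q^n}$ in $1+q\mathbb Z_{(p)}[\zeta_N][[q]]$. Then some $w_P$ has the form $1+aq^n+\cdots$ with $p\nmid a$.

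*Case 1: a prime $r\notin S$ divides $n$.* The definition of $T_r$ gives
$$\prod_{j=0}^{r-1}w_P\Bigl(\frac{\tau+j}r\Bigr)\equiv\frac{w_{T_rP}(\tau)}{w_{\langle r\rangle P}(r\tau)}\pmod{W^p}.$$
Taking logarithms shows that the left side is $1+ra\,q^{n/r}+\cdots$. The right side is $1+O(q^n)$. So $p\mid ra$, a contradiction.

*Case 2: $n$ is an $S$-number.* Write $w_P=w'v^p$ with $w'\in W'_S$ and $v\in W_{M'}$, for some $S$-number $M'$. Expand
$$v=\prod_{s\in\frac1{M'}\mathbb Z_{>0}}(1-b_sq^s),$$
where the $b_s$ are $p$-integral. The coefficient of $q^s$ in $\log v$ is $-\sum_kb_{s/k}^{\,k}/k$. When $s$ is an $S$-unit, only $S$-unit indices $s/k$ occur in this sum.

At $S$-units, $p\log v$ and $\log w_P$ have the same coefficients. By induction $b_s=0$ for all $S$-units $s<n$. Then $a=-pb_n$, again a contradiction.

So $\kappa(y)=1$, and $y=0$ by Proposition 4.1. ∎

**Lemma 6.2.** *Let $x\in\Pi_S$, and let $b_\ell\in\mathbb Q_\ell$ for $\ell\in S$. Then*
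$$y=x\prod_{\ell\in S}(n(b_\ell)-1)\ \in\ U/p.$$

*Proof.* Let $x$ have level $M$, an $S$-number. By successive approximation, each $\kappa(xd)$ is represented by a convergent product of factors $1-\zeta q^{m/M}$ with $\zeta\in\mu_M$.

The operator $n(b_\ell)-1$ kills such a factor when $v_\ell(m)$ is large. So $\prod_{\ell\in S}(n(b_\ell)-1)$ kills all but finitely many of the factors in which $m$ is an $S$-number. The factors in which $m$ is not an $S$-number contribute an element of $W_S'$. Hence
$$\kappa(yd)\equiv\prod_{(s,\beta)}(1-e(\beta)q^s)^{m_d(s,\beta)}\pmod{W'_SW^p}.$$
Here $(s,\beta)$ runs over a finite set, with $s$ an $S$-unit and $\beta\in\mathbb Z[1/S]$. The integers $m_d(s,\beta)$ can be chosen to depend only on $\pm d$ modulo $M$.

Choose an $S$-number $M_1$ divisible by $M$, by every prime in $S$, and by the denominators of all the $\beta$. For $a\in(\mathbb Z/M_1)^\times$, let $u_{s,\beta,a}\in\Pi_S\cap U/p$ be the class of $E_{a/M_1,\,a\beta}(M_1s\tau)$. Then $u_{s,\beta,a}\,d=u_{s,\beta,ad}$, and
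$$\kappa(u_{s,\beta,a})=\prod_{m>0,\ m\equiv\pm a\ (M_1)}(1-e(m\beta)q^{ms}).$$
In this product, $ms$ is an $S$-unit only for $m=1$. So modulo $W'_S$ the product equals $1-e(\beta)q^s$ if $a=\pm1$, and equals $1$ otherwise.

Put
$$u=\sum_{a\in(\mathbb Z/M_1)^\times/\pm1}\ \sum_{(s,\beta)}m_a(s,\beta)\,u_{s,\beta,a^{-1}} .$$
Then $(y-u)d$ is negligible for every $d$. Lemma 6.1 gives $y=u$. ∎

*Proof of Theorem D.* Suppose that $x\in\Pi$ has nonzero image in $Q$, and choose $S$ with $x\in\Pi_S$. By Proposition 5.3, we can choose the $b_\ell$ one at a time so that $x\prod_{\ell\in S}(n(b_\ell)-1)$ still has nonzero image in $Q$. This contradicts Lemma 6.2. ∎

## 7. Descent to level $N$

**Lemma 7.1.** *Let $\mathcal G=\prod_\ell\mathcal G_\ell$ be a closed subgroup of $GL_2(\hat{\mathbb Z})$. Suppose that for every $\ell$:*

$(*)$ *every continuous character $\mathcal G_\ell\to\mathbb Q_p/\mathbb Z_p$ that kills all elements with eigenvalue $1$ is trivial.*

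*Then $H^1(\mathcal G,U)[p^\infty]=0$.*

*Proof.* Tensor all modules with $\mathbb Z_{(p)}$. By Lemma 3.2, $U$ is then a direct summand of $\mathcal D$. By Lemma 3.1, it suffices to show that $H^1(\mathcal G,\bigotimes_T\bar C_\ell)=0$ for all $T$. All the factors are flat, so inflation–restriction reduces this to $H^1(\mathcal G_\ell,\bar C_\ell)=0$.

The module $C^\infty(\Omega_\ell,\mathbb Z_{(p)})$ is a union of permutation modules, so it has no $H^1$. Therefore $H^1(\mathcal G_\ell,\bar C_\ell)$ is the kernel of
$${\rm Hom}(\mathcal G_\ell,\mathbb Q_p/\mathbb Z_p)=H^2(\mathcal G_\ell,\mathbb Z_{(p)})\to H^2(\mathcal G_\ell,C^\infty(\Omega_\ell,\mathbb Z_{(p)})).$$
Restricting to the stabilizer of a vector and evaluating at that vector shows that a character in the kernel kills every such stabilizer. It is trivial by $(*)$. ∎

Let $\Gamma$ be $\Gamma_0(N)$, $\Gamma_1(N)$ or $\Gamma(N)$, with closure $\hat\Gamma=\prod_\ell\Gamma_\ell$ in $SL_2(\hat{\mathbb Z})$. We may assume $N\ge5$, since otherwise the genus is zero.

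Let $\mathcal X$ be the group of characters $\chi$ of $\hat\Gamma$ for which some $u\in A^\times$ satisfies $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in\Gamma$. At the standard parabolic generator of a cusp, such a character takes the value $e({\rm ord}\,u)$.

**Lemma 7.2.** *Let $K\subset\mathbb Q^{\rm ab}$, let $H={\rm Gal}(\mathbb Q^{\rm ab}/K)$, and put $\mathcal G=\hat\Gamma\cdot{\rm diag}(1,H)$. Assume that $H^1(\mathcal G,U)[p^\infty]=0$. Then each $P\in J_\Gamma(K)[p^\infty]$ gives a continuous character $\chi$ of $\hat\Gamma$ of $p$-power order such that:*

1. *$\chi$ takes values in $K$ on diagonal matrices;*
2. *$\chi$ is trivial on the elements of order $3$ in $\Gamma$;*
3. *if $\chi\in\mathcal X$, then $P$ is cuspidal.*

*Proof.* The cusp $\infty$ is rational, so $P=[D]$ for a $K$-rational divisor $D$. Write $p^kD={\rm div}\,f_0$ with $f_0\in K(X_\Gamma)$. Applying Theorem D $k$ times gives $f_0=uf^{p^k}$ with $u\in A^\times$ and $f\in\mathcal F^\times$. The divisor of $f$ on $\mathfrak H$ is the pullback of $D$.

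The group $\mathcal G$ fixes $f_0$. So $g\mapsto fg/f$ is a cocycle with values in $U$, and its class is killed by $p^k$. By hypothesis, we can multiply $f$ by a unit so that $fg/f$ is constant for all $g\in\mathcal G$.

Normalize $f$ to have leading coefficient $1$. Then ${\rm diag}(1,H)$ fixes $f$, and $\hat\Gamma$ acts on $f$ by a character $\chi$. Replacing $(P,f)$ by $(mP,f^m)$ for a suitable $m$ prime to $p$, we may assume that $\chi$ has $p$-power order.

Property (1) holds because diagonal matrices commute with ${\rm diag}(1,H)$. Property (2) holds because the order of $f$ at the corresponding fixed point is divisible by $3$. For (3), let $u'$ be a unit with character $\chi$. Then $f/u'$ is a function on $X_\Gamma$ whose divisor agrees with $D$ away from the cusps. ∎

*Proof of Theorem B.* Let $\Gamma$ be $\Gamma_1(N)$ or $\Gamma(N)$, and take $K=\mathbb Q^{\rm ab}$. If $\ell\nmid N$, then $\Gamma_\ell=SL_2(\mathbb Z_\ell)$ is generated by unipotent elements. If $\ell\mid N$, then $\Gamma_\ell$ is pro-$\ell$. If $p^k\|N$ with $k\geq1$, then $\Gamma_p$ has the following topological generators.

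* For $\Gamma_1(N)$, take the parabolic generators at $\infty$ and $0$. Every element of $\Gamma_p$ has the form $n^-(c)\,{\rm diag}(a,a^{-1})\,n(b)$. Applying this decomposition to $n(1)n^-(a-1)$ produces the diagonal factors.
* For $\Gamma(N)$, take the parabolic generators at $\infty$, $0$ and $1$. They span the Frattini quotient $\mathfrak{sl}_2(\mathbb F_p)$.

So $(*)$ holds for all $\ell$, and every character $\chi$ of $\hat\Gamma$ of $p$-power order factors through $\Gamma_p$. By Lemmas 7.1 and 7.2, it suffices to show that every such $\chi$ lies in $\mathcal X$. Note that $\mathcal X$ contains the $p$-primary component of each of its elements.

Suppose first that $p\nmid N$. The abelianization of $SL_2(\mathbb Z_p)$ is trivial for $p\geq5$ and has order $3$ for $p=3$. The unit $E_{0,1/N}$ has leading power $q^{1/12}$, so its character has order divisible by $3$. This settles the case $p\nmid N$.

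Now suppose $p^k\|N$ with $k\ge1$. Each of the listed generators is conjugate in $\Gamma_p$ to its $(1+p^k)^2$-th power, so $\chi$ sends it into $\mu_{p^k}$. It therefore suffices to realize all elements of $p^{-k}\mathbb Z_{(p)}/\mathbb Z_{(p)}$, independently at the listed cusps, as orders of units. The order of $E_{x,y}$ at a cusp $a/c$ of width $w$ is $\frac w2B_2(\{ax+cy\})$.

* For $\Gamma(N)$, the units $E_{1/N,0}$, $E_{0,1/N}$ and $E_{1/N,-1/N}$ have orders at $(\infty,0,1)$ congruent to
$$\tfrac1{2N}(1,0,1),\qquad\tfrac1{2N}(0,1,1),\qquad\tfrac1{2N}(1,1,0).$$
The three integer vectors have determinant $\pm2$, so they suffice.
* For $\Gamma_1(N)$, the units $E_{0,2/N}/E_{0,1/N}$ and $E_{0,3/N}/E_{0,2/N}$ have orders at $(\infty,0)$ congruent to $(0,\frac3{2N})$ and $(0,\frac5{2N})$. Together with their Fricke transforms they suffice.

So $J_\Gamma(\mathbb Q^{\rm ab})[p^\infty]$ is cuspidal. The reverse inclusion holds because the cusps are defined over $\mathbb Q(\zeta_N)$. ∎

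*Proof of Theorem C.* By Theorem A, it suffices to show that every $P\in J_0(N)(K)[p^\infty]$ is cuspidal.

In case (1), the pullback of $P$ to $J_1(N)$ is cuspidal by Theorem B. Pushing it forward multiplies $P$ by the degree of $X_1(N)\to X_0(N)$. This degree divides $\varphi(N)$, so it is prime to $p$ and $P$ is cuspidal.

In case (2), the group $H={\rm Gal}(\mathbb Q^{\rm ab}/K)$ contains the pro-$p$ Sylow subgroup $\prod_\ell H_\ell$ of $\hat{\mathbb Z}^\times$. The group $\Gamma_\ell$ is generated by unipotent and diagonal matrices. For $h\in H_\ell$, both ${\rm diag}(1,h)$ and ${\rm diag}(h,1)$ have eigenvalue $1$. So $\Gamma_\ell\cdot{\rm diag}(1,H_\ell)$ satisfies $(*)$.

The product of these groups has index prime to $p$ in $\mathcal G=\hat\Gamma\cdot{\rm diag}(1,H)$. Restriction to it is injective on $p$-primary cohomology, so Lemma 7.1 gives $H^1(\mathcal G,U)[p^\infty]=0$.

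Let $\chi$ be the character given by Lemma 7.2. Since $\zeta_p\notin K$, it is trivial on diagonal matrices. It is thus determined by its values at $n(1)$ and $n^-(-N)$. Conjugating by diagonal matrices shows that these values are $24$-th roots of unity. Hence $\chi=1$ if $p\ge5$.

Let $p=3$. For $d\mid N$, let $\nu_d$ be the character of the weight $4$ form $\eta(d\tau)^8$. It is trivial on diagonal matrices, and its values at the two generators are $(\zeta_3^d,\zeta_3^{N/d})$. Moreover $\nu_d/\nu_1\in\mathcal X$.

If $3\mid N$, these values show that $\chi\in\langle\nu_1,\nu_N\rangle$. If $3\nmid N$, then $\chi$ factors through $SL_2(\mathbb Z_3)$ and is a power of $\nu_1$. In both cases $\chi\in\nu_1^a\mathcal X$ for some $a$.

* Suppose $\Gamma_0(N)$ contains an element of order $3$. Then $\chi$ and all characters in $\mathcal X$ are trivial on it, while $\nu_1$ is not. So $3\mid a$.
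* Otherwise, either $9\mid N$ and $\nu_3=1$, or a prime $\ell\equiv2\pmod3$ divides $N$ and $\nu_\ell=\nu_1^2$. In both cases $\nu_1\in\mathcal X$.

Thus $\chi\in\mathcal X$, and $P$ is cuspidal. ∎
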